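\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}

\def\RR{{\mathbb R}}\def\TT{{\mathbb T}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}
\def\cZ{{\mathcal Z}}\def\cL{{\mathcal L}}\def\e{{\varepsilon}}
\newcommand{\diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title{Centralizers of derived-from-Anosov systems on $\TT^d$:\\ domination implies rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth $\ZZ^k$-action on $\TT^d$ with totally irreducible, hyperbolic, higher rank linear part is smoothly conjugate to an affine action as soon as one of its elements has a dominated splitting. Consequently, a diffeomorphism which has a dominated splitting and is homotopic to a totally irreducible Anosov automorphism is smoothly conjugate to it, unless its centralizer acts on homology through a virtually cyclic group.
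\end{abstract}

\section{Introduction}

The \emph{centralizer} $\cZ(f)$ of a $C^\infty$ diffeomorphism $f$ of a closed manifold is the group of $C^\infty$ diffeomorphisms commuting with $f$. It is \emph{virtually trivial} if the powers of $f$ form a subgroup of finite index. Smale \cite{Sm} asked whether a typical diffeomorphism commutes only with its powers, and the answer is positive in the $C^1$ category \cite{BCW}. The complementary problem is to describe the exceptions. One expects that a large centralizer, together with some hyperbolicity, forces $f$ to be algebraic.

A diffeomorphism $f$ of $\TT^d$ induces a matrix $L_f\in{\rm GL}(d,\ZZ)$, its \emph{linear part}. If $L_f$ is Anosov, $f$ is called \emph{derived-from-Anosov}, and it is semi-conjugate to $L_f$ by a map $h$ \cite{F}. We say that $L_f$ is \emph{totally irreducible} if all its positive powers have irreducible characteristic polynomials.

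When $f$ itself is Anosov, the expectation is confirmed by the global rigidity theorem of Rodriguez Hertz and Wang \cite{RW}, which builds on \cite{KSp,FKS}. The proof starts from the fact that $h$ is a bi-H\"older homeomorphism, and from the uniform foliations of $f$.

Much less is known without an Anosov element. Gan, Shi, Xu and Zhang \cite{GSXZ} proved that a partially hyperbolic derived-from-Anosov diffeomorphism of $\TT^3$ has virtually trivial centralizer or is smoothly conjugate to its linear part. They use dynamical coherence, quasi-isometry of the foliations, and the fact that such a map is accessible or Anosov. These tools are not available in general in higher dimension. There are dichotomies for perturbations of algebraic systems \cite{DWX,Sa1}. Sandfeldt \cite{Sa2} obtained global rigidity on some two-step nilmanifolds, given a partially hyperbolic element with one-dimensional center and quasi-isometric strong foliations. With no hyperbolicity assumption on the action, Kalinin and Katok \cite{KK} and Katok and Rodriguez Hertz \cite{KR} obtained measure-theoretic rigidity, when the Lyapunov exponents of the linear part are simple and pairwise non-proportional.

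We show that the weakest usual form of uniform hyperbolicity is enough, in every dimension. A continuous $Df$-invariant splitting $T\TT^d=E\oplus F$ into non-zero bundles is \emph{dominated} if, for some $N\geq 1$ and all $z$,
$$\|Df^N|_{E(z)}\|\cdot\|Df^{-N}|_{F(f^Nz)}\|\leq \tfrac12 .$$

\begin{theoremalph}\label{thm.A}
Let $f\in\diff^\infty(\TT^d)$ have a dominated splitting, and assume that $L_f$ is Anosov and totally irreducible. Then one has the following dichotomy:
\begin{itemize}
\item either the group $\{L_g: g\in\cZ(f)\}$ is virtually cyclic;
\item or $f$ is $C^\infty$-conjugate to $L_f$.
\end{itemize}
In the first case, if the points $z$ with $h^{-1}(h(z))=\{z\}$ are dense, then $\cZ(f)$ is virtually trivial and at most $|\det(L_f-\Id)|$ of its elements are homotopic to the identity.
\end{theoremalph}

Theorem~\ref{thm.A} is a corollary of the following global rigidity theorem.

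\begin{theoremalph}\label{thm.B}
Let $\alpha$ be a $C^\infty$ action of $\ZZ^k$ on $\TT^d$. Assume that the group of linear parts contains a totally irreducible Anosov matrix and is not virtually cyclic. If one element of $\alpha$ has a dominated splitting, then $\alpha$ is $C^\infty$-conjugate to an affine action.
\end{theoremalph}

\begin{Remark}\rm
\begin{enumerate}
\item Neither bundle is assumed to be uniformly contracted, uniformly expanded or integrable, and their dimensions are arbitrary. In particular, the theorems cover all partially hyperbolic diffeomorphisms in these homotopy classes, with center of any dimension. No invariant volume, dynamical coherence, accessibility or bunching is assumed. Multiple and proportional Lyapunov exponents are allowed.
\item Under the hypothesis on the linear parts, having an element with a dominated splitting is necessary and sufficient for smooth rigidity. It is not automatic. One can blow up the fixed point of the standard ${\rm SL}(d,\ZZ)$-action and insert an invariant disc, see \cite{FM}. Restricting to an abelian subgroup gives an action on $\TT^d$ which is not even topologically conjugate to its linear part.
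\item Irreducibility cannot be dropped. The product of the previous example with a high power of a linear Anosov action has partially hyperbolic elements and is not conjugate to its linear part.
\end{enumerate}
\end{Remark}

The proof has three parts. First, $h$ is a diffeomorphism along almost every Pesin manifold, and its inverse is H\"older at almost every point (Theorem~\ref{thm.typical}). This extends results of \cite{KK,KR} to the linear parts considered here. Second, domination makes this information uniform in one Lyapunov direction, and we transfer the uniformity to the other directions through hyperbolic orbits which meet every linear leaf. Third, once $h$ is a homeomorphism, we compare Lyapunov exponents along the walls of the Weyl chambers, show that $\alpha$ has an Anosov element, and apply \cite{RW}.

On $\TT^3$, the partially hyperbolic theorem of \cite{GSXZ} gives virtual triviality without the density assumption in Theorem~\ref{thm.A}. We do not know whether this persists.

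\begin{Question}
In the first case of Theorem~\ref{thm.A}, can $\cZ(f)$ contain infinitely many elements homotopic to the identity?
\end{Question}

\section{Preliminaries}

We write $M$ for the torus on which $\alpha$ acts, $\TT^d$ for the torus on which its linear part $\rho$ acts, and $\Leb$ for the Haar measure. Differences of values of $h$ along a leaf are computed in the universal cover.

\subsection{Dominated splitting and semi-conjugacy}\label{s.standing}

The bundles of a dominated splitting of $f$ are H\"older continuous, and they are preserved by $\cZ(f)$ \cite{DWX}. If $L_f$ is Anosov, the semi-conjugacy $h:M\to\TT^d$ is H\"older continuous, with some exponent $\theta\in(0,1]$, and its lift is at bounded distance from the identity. For $g\in\cZ(f)$ one has
\begin{equation}\label{e.cg}
h\circ g=L_g\circ h+c_g,\qquad\text{where } L_fc_g=c_g .
\end{equation}
Indeed, on the universal cover $u=h\circ g-L_g\circ h$ is bounded and $u\circ f-L_fu$ is constant, so $u$ is constant.

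Let $\alpha$ be as in Theorem~\ref{thm.B}. The matrices $\rho(b)$ are units of a number field of degree $d$. Those $b$ for which $\rho(b)$ is not Anosov or not totally irreducible lie in finitely many subgroups of infinite index. If $E\oplus F$ is dominated for $\alpha(a)$, it is dominated for $\alpha(Na+b)$ when $N$ is large in terms of $b$. Hence it is dominated for some $\alpha(a_0)$ with $\rho(a_0)$ Anosov and totally irreducible.

Diffeomorphisms commuting with an Anosov automorphism are affine \cite{AP}, so it suffices to prove Theorem~\ref{thm.B} for a subgroup containing $a_0$. By \eqref{e.cg}, we may therefore make the following \textbf{standing assumptions}:
$$k=2,\qquad \rho\text{ is faithful},\qquad h\circ\alpha(b)=\rho(b)\circ h\quad\text{for all }b\in\ZZ^2 .$$

\subsection{The linear action}

Write $\RR^d=\bigoplus V_\chi$ for the Lyapunov splitting of $\rho$, with a Euclidean norm such that $|\rho(b)t|=e^{\chi(b)}|t|$ on $V_\chi$. The functionals $\chi$ are non-zero and span $(\RR^2)^*$. The \emph{class} $[\chi]$ consists of the positive multiples of $\chi$, and $V_{[\chi]}$ is the sum of the corresponding spaces.

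An element $a\in\ZZ^2$ is \emph{regular} if no $\chi$ vanishes on it. We write $V^s_a,V^u_a$ for its stable and unstable spaces, and $e_j(a)$ for the sum of its $j$ largest exponents. A \emph{wall vector} of $\chi$ is a unit vector $b_0\in\ker\chi$. An element $a$ is \emph{far along $b_0$} if $\langle a,b_0\rangle$ is large and $0<\chi(a)\leq C_*$. The constant $C_*$ is fixed so that such elements exist arbitrarily far.

\begin{Theorem}[\cite{Be}]\label{thm.berend}
Under the standing assumptions, every closed $\rho$-invariant subset of $\TT^d$ is finite or equal to $\TT^d$.
\end{Theorem}

\begin{Lemma}\label{l.fourier}
There is $C>0$ such that the following hold for small $\varrho>0$.
\begin{enumerate}
\item Let $\Omega\subset\TT^d$ be compact. In any cube of side at least $\varrho^{-2d}$ in a coset of $V_\chi$, the proportion of points within $\varrho$ of $\Omega$ is at least $\Leb(\Omega)-C\varrho$.
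\item Fix $J$, and let $\varrho$ be small in terms of $J$. For $1\le j\le J$, let $Z_j$ be a union of $N_j$ balls of radius $\varrho$. Suppose that $\chi(b_{j+1}-b_j)\geq(d+1)\log(1/\varrho)$ for some $\chi$ and all $j$. Then
$$\Leb\Big(\bigcap_j\rho(b_j)^{-1}Z_j\Big)\leq\prod_j CN_j\varrho^d.$$
\end{enumerate}
\end{Lemma}
\begin{proof}
Fix a complex eigenvector $e$ belonging to $V_\chi$. By irreducibility and Liouville's inequality, $|\langle n,e\rangle|\geq c|n|^{1-d}$ for $0\neq n\in\ZZ^d$. So the average of the character $n$ over a cube of side $R$ is $O(|n|^{d-1}/R)$. Choose a function $\psi$ between the indicators of $\Omega$ and of its $\varrho$-neighborhood, smooth at scale $\varrho$. Then $\sum|\hat\psi(n)||n|^{d-1}=O(\varrho^{1-2d})$, which gives the first item.

For the second, use Fej\'er kernels to majorize the indicator of $Z_j$ by a non-negative trigonometric polynomial of degree $O(1/\varrho)$ and integral at most $CN_j\varrho^d$. There is no non-trivial relation $\sum_j\rho(b_j)^{T}n_j=0$ among the frequencies: after pairing with $e$, the last non-zero term exceeds the sum of the others. So the integral of the product is the product of the integrals.
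\end{proof}

\subsection{Criteria for hyperbolicity and rigidity}

\begin{Theorem}[\cite{RW}]\label{thm.RW}
A $C^\infty$ action of $\ZZ^k$ on $\TT^d$ which has an Anosov element, and whose linear part has no rank-one factor, is $C^\infty$-conjugate to an affine action.
\end{Theorem}

Our $\rho$ has no rank-one factor, since it is totally irreducible and faithful.

\begin{Theorem}[\cite{DG}]\label{thm.DG}
Consider a H\"older ${\rm GL}(d,\RR)$-cocycle over a transitive Anosov diffeomorphism. Suppose that all periodic orbits have the same Lyapunov exponents $\lambda_1\geq\dots\geq\lambda_d$, and that $\lambda_j>\lambda_{j+1}$. Then the cocycle has a dominated splitting whose dominating bundle has dimension $j$.
\end{Theorem}

In \cite{DG} this is proved over subshifts of finite type. It passes to Anosov maps through Markov partitions and the singular value criterion of \cite{BG}.

\begin{Lemma}\label{l.uniform}
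Let $E$ be a continuous $\alpha$-invariant bundle. If the exponents of $\alpha(a)$ on $E$ are negative for every ergodic $\alpha$-invariant measure, then $\alpha(a)$ contracts $E$ uniformly.
\end{Lemma}
\begin{proof}
Otherwise some $\alpha(a)$-invariant measure has non-negative top exponent on $E$ \cite{Sc}. Its images under $\alpha$ have the same top exponent. The integrated top exponent is affine and upper semi-continuous. Averaging over $\ZZ^2$ and taking an ergodic component gives a contradiction.
\end{proof}

\subsection{Pesin theory and normal forms}

We use Lyapunov charts and the stable manifold theorem as in \cite{BP,BRW}. An ergodic $\alpha$-invariant measure $\nu$ has Lyapunov functionals $\beta$, with $\log\|D\alpha(b)\xi\|=\beta(b)+o(|b|)$ on the corresponding Oseledets spaces. The functionals which are positive on a given finite non-empty subset of $\ZZ^2$ determine, at almost every $z$, a smooth Pesin manifold tangent to the sum of their Oseledets spaces. Examples are the unstable manifold $U_a(z)$ of $\alpha(a)$ and the coarse manifold $W^{[\beta]}(z)$. Since $h$ is continuous,
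\begin{equation}\label{e.coarse}
h\big(W^{[\beta]}(z)\big)\subset h(z)+V_{[\beta]},
\end{equation}
where $V_{[\beta]}=0$ if $[\beta]$ is not a class of $\rho$. The forward growth rates of $\|\wedge^jD\alpha(na)\|$ are constant on almost every stable manifold of $\alpha(a)$ \cite{Ru}.

A \emph{block} is a compact set of large measure on which the finitely many measurable objects under consideration are continuous. Any compact piece of a Pesin manifold of $z$ can be contracted by the action into a small neighborhood of an iterate of $z$ lying in a block. Thus an equivariant property which holds near $z$ in the manifold, for almost every $z$, holds on the whole manifold. We call this \emph{globalization}.

Let $w_1,\dots,w_N$ be the positive exponents of $\alpha(a)$, with multiplicity, and give the $i$-th coordinate of $\RR^N$ the weight $w_i$. A monomial in the $i$-th component of a map is \emph{sub-resonant} if its weight is at most $w_i$; constants are included. The polynomial diffeomorphisms with only sub-resonant monomials form a Lie group $G$. Norms of polynomial maps refer to their coefficients.

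\begin{Theorem}[\cite{KSa}]\label{thm.normal}
There is a measurable family of $C^\infty$ diffeomorphisms $\Phi_z:\RR^N\to U_a(z)$ with the following properties. One has $\Phi_z(0)=z$, and $D_0\Phi_z$ sends the $i$-th axis into the Oseledets space of $w_i$. The transitions $\Phi_{z'}^{-1}\Phi_z$, for $z'\in U_a(z)$, and the maps
$$P_{b,z}=\Phi_{\alpha(b)z}^{-1}\circ\alpha(b)\circ\Phi_z$$
belong to $G$.
\end{Theorem}

We apply \cite{KSa} to the ergodic components of $\alpha(a)$, which all have the same exponents. The assertion on $P_{b,z}$ follows from the uniqueness of normal forms up to $G$, proved there.

\subsection{The semi-conjugacy at typical points}

By amenability there is an ergodic $\alpha$-invariant measure $\mu$ with $h_*\mu=\Leb$. Let $\Lambda$ be its support. The next theorem does not use domination. It is proved in Appendix~\ref{s.appendix}.

\begin{Theorem}\label{thm.typical}
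The Lyapunov functionals of $\mu$ are those of $\rho$, with the same multiplicities. There are $\kappa>0$ and an invariant set of full measure, whose points we call \emph{typical}, such that for typical $z$ and regular $a$:
\begin{enumerate}
\item $U_a(z)\subset\Lambda$, and $h$ maps $U_a(z)$ diffeomorphically onto $h(z)+V^u_a$;
\item every point of $h(z)+V^u_a$ has exactly one preimage in $M$;
\item $d(w,z)\leq C(z)\,d(h(w),h(z))^\kappa$ for all $w\in M$.
\end{enumerate}
\end{Theorem}

We also call $h(z)$ typical, and write $\sigma(x)$ for the preimage of $x$ whenever it is unique. By equivariance, $h$ maps the strong stable and strong unstable leaves inside a typical leaf to cosets of the corresponding linear subspaces.

\section{Rigidity under domination: Proof of Theorems~\ref{thm.A} and \ref{thm.B}}

Let $f=\alpha(a_0)$ have the dominated splitting $E\oplus F$, and put $L=\rho(a_0)$, $V^s=V^s_{a_0}$, $V^u=V^u_{a_0}$. After some preparation, we show that $h$ is a homeomorphism, distinguishing whether or not $\dim F=\dim V^u$. We then show that $f$ is Anosov.

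\subsection{Preliminary lemmas}

The first lemma finds a hyperbolic forward orbit on \emph{every} leaf of $V_\chi$.

\begin{Lemma}\label{l.orbit}
Let $a$ be regular, $\chi(a)>0$ and $\e>0$. There are $R,C,r_0>0$ with the following property. For every $x\in\TT^d$ there is $t\in V_\chi$, $|t|\leq R$, such that every $z\in h^{-1}(x+t)$ satisfies:
\begin{enumerate}
\item $\big|\log\|\wedge^jD\alpha(na)(z)\|-ne_j(a)\big|\leq\e n+C$ for all $j$ and $n\geq0$;
\item if $\lambda<0$ is an exponent of $\rho(a)$ and $v\in V^\lambda:=\bigoplus_{\chi'(a)\leq\lambda}V_{\chi'}$ has $|v|\leq r_0$, then some $w\in h^{-1}(x+t+v)$ satisfies
$$d\big(\alpha(na)w,\alpha(na)z\big)\leq Ce^{n(\lambda+\e)}\quad\text{for all }n\geq 0.$$
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $\cL$ be a block of typical points, let $\ell$ be a large integer, and put $\Omega=h(\cL\cap\alpha(-\ell a)\cL)$. By Theorem~\ref{thm.typical}(3) there is $\tau$, independent of $\cL$, such that the following holds for $\varrho=e^{-\tau\ell}$ and large $\ell$. If $y\in\cL$ and $d(h(w),h(y))=O(\varrho)$, then the $\alpha(a)$-orbits of $w$ and $y$ stay $e^{-\ell}$-close for $\ell$ steps. Fix an integer $p\geq 1$ with $p\chi(a)\geq(2d+1)\tau$, and take $\mu(\cL)>1-2^{-p-2}$.

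\begin{Claim}
For every $x$ there is a bounded $t\in V_\chi$ such that $\rho(i\ell a)(x+t)$ is within $O(\varrho)$ of $\Omega$ for all $i\geq0$.
\end{Claim}
\begin{proof}[Proof of the claim]
We use the selection argument of \cite{PS}. Take nested dyadic grids in $V_\chi$, with level $i$ having side between $\varrho e^{-i\ell\chi(a)}$ and twice this number. Start from a cube of level $-p$ containing $0$. For $i\geq0$, delete the cubes of level $i$ whose image under $t\mapsto\rho(i\ell a)(x+t)$ misses the $\varrho$-neighborhood of $\Omega$. By Lemma~\ref{l.fourier}(1), they occupy a proportion at most $2^{-p}$ of each cube of level $i-p$. So the volume $m_i$ surviving level $i$ satisfies $m_i\geq m_{i-1}-2^{-p}m_{i-p}$. By induction $m_i\geq m_{i-1}/2$. The surviving closed sets therefore have a common point.
\end{proof}

Let $z\in h^{-1}(x+t)$. By the claim, its orbit $e^{-\ell}$-shadows a chain of orbit segments of length $\ell$, which start at points $y_0,y_1,\ldots$ of $\cL$ and end in $\cL$. Concatenate the Lyapunov charts of these segments, with parameter much smaller than $\e$, as in \cite{Ka}. For large $\ell$, the map $\alpha(a)$ is then $C^1$-close at each step to a block diagonal map whose rates are close to those of $\rho(a)$. The invariant cone fields give item (1).

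The Hadamard--Perron theorem gives a stable manifold of the chain. It contains $z$, and it is subfoliated by strong stable discs $W^\lambda$ which are contracted at rate at least $e^{\lambda+\e}$. These objects have uniform size and depend continuously on the chain in the product topology.

Modify the chain by following the true orbit of $y_n$ after the first $n$ segments. The stable manifold of the modified chain is part of a typical stable leaf, so $h$ maps its strong stable discs into cosets of $V^\lambda$. Letting $n\to\infty$, we get $h(W^\lambda(z))\subset x+t+V^\lambda$.

Finally, $W^\lambda(z)$ is as $C^0$-close as we wish to $W^\lambda(y_0)$ when $\ell$ is large. On the latter disc, $h$ is a diffeomorphism onto a neighborhood of $h(y_0)$ in its coset, of uniform size. By degree, $h(W^\lambda(z))$ contains a ball of uniform radius $r_0$ around $x+t$. This gives item (2).
\end{proof}

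We say that $V_\chi$ is \emph{uniform} if there are $C,\gamma>0$ such that
$$d\big(\sigma(x),\sigma(x+t)\big)\leq C|t|^\gamma$$
for almost every $x$ and all $t\in V_\chi$ with $|t|\leq1$.

\begin{Proposition}\label{p.spread}
If one Lyapunov space is uniform, then $h$ is a homeomorphism with H\"older inverse.
\end{Proposition}
\begin{proof}
Let $V_\chi$ be uniform, and let $\chi'$ be non-proportional to $\chi$. Choose a wall vector $b_0$ of $\chi$ with $\chi'(b_0)<0$, and fix $c\in\ZZ^2$ with $\chi(c)<-C_*$. Take $a$ far along $b_0$ and put $q=a+c$. Then $\chi(q)<0$ and $\chi'(q)<0$.

Let $x$ be typical and let $t$ be given by Lemma~\ref{l.orbit} with $\e=1$. For almost every $x$ and almost every $v\in V_{\chi'}$ with $|v|\leq r_0$, the point $x+v$ is also typical. By Theorem~\ref{thm.typical}(2), $x+t$ and $x+t+v$ then have unique preimages. Lemma~\ref{l.orbit}(2) gives
$$d\big(\alpha(nq)\sigma(x+t),\alpha(nq)\sigma(x+t+v)\big)\leq Ce^{n(\chi'(a)+1+O(|c|))}\leq Ce^{-n},$$
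if $a$ is far enough. Since $V_\chi$ is uniform and $|\rho(nq)t|\leq Re^{n\chi(q)}$, we may remove $t$ from both points at an exponentially small cost. Hence, for some $\delta>0$,
$$d\big(\sigma(\rho(nq)x),\sigma(\rho(nq)x+\rho(nq)v)\big)\leq Ce^{-\delta n}.$$
The constants do not depend on $x$ or $v$, and $\sigma$ is continuous along typical leaves. So $V_{\chi'}$ is uniform.

Repeating the argument from $\chi'$, we see that all Lyapunov spaces are uniform. By Fubini's theorem, $\sigma$ agrees almost everywhere with a H\"older map $\TT^d\to M$. This map is a right inverse of $h$, so it is injective. It is onto by invariance of domain.
\end{proof}

\subsection{The index differs from that of $L$: H\"older conjugacy}

Replacing $a_0$ by $-a_0$ if necessary, assume that $\dim F\leq\dim V^u$. Let $F_0\subset V^u$ be the sum of the most expanded Lyapunov spaces of $L$ with $\dim F_0=\dim F$. It exists because $\mu$ has the exponents of $\rho$.

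For typical $x$, we call $\sigma(x+F_0)$ a \emph{typical $F$-leaf}. It is a strong unstable Pesin manifold contained in $\Lambda$, and by domination it is tangent to $F$ at all its points. By Theorem~\ref{thm.typical}(2) its lift to $\RR^d$ is closed. Hence around each of its points it contains a Lipschitz graph of uniform size. We write $d_F$ for the distance in the leaves.

\begin{Proposition}\label{p.other}
If $\dim F<\dim V^u$, then $h$ is a homeomorphism with H\"older inverse.
\end{Proposition}
\begin{proof}
\begin{Claim}
$F$ is uniformly expanded by $f$ over $\Lambda$.
\end{Claim}
\begin{proof}[Proof of the claim]
Otherwise some $f$-ergodic measure on $\Lambda$ has a non-positive exponent in $F$. By domination, all its exponents in $E$ are negative. So some $z\in\Lambda$ has a strong stable manifold $W$ tangent to $E(z)$, and $h(W)\subset h(z)+V^s$. The $F$-leaf of every typical point near $z$ crosses $W$. Thus $h$ sends a set of positive $\mu$-measure into $h(z)+V^s+F_0$. This set has zero Haar measure, which is a contradiction.
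\end{proof}

Let $B_r$ be the ball of radius $r$ in $F_0$. For $x\in\TT^d$ define
$$\Delta(x)=\lim_{r\to0}\ \sup_{x'}\ \operatorname{diam}_F\sigma(x'+B_r)\in[0,\infty],$$
where $x'$ ranges over the points within $r$ of $x$ that lie in the image of a typical $F$-leaf. The function $\Delta$ is upper semi-continuous. It satisfies $\Delta(\rho(b)x)\leq C_b\Delta(x)$, and $\Delta(L^nx)\geq2\Delta(x)$ for some fixed $n$.

\begin{Claim}
$\Delta$ vanishes identically.
\end{Claim}
\begin{proof}[Proof of the claim]
If not, $\Delta$ is unbounded, so the closed invariant set $Y=\{\Delta=\infty\}$ is non-empty. At a typical point $\Delta=0$, by Theorem~\ref{thm.typical}(3), because a connected subset of a leaf which is small in $M$ is small for $d_F$. By Theorem~\ref{thm.berend}, $Y$ is finite.

Take $x\in Y$ and a radius $s>0$ such that $x+\partial B_s$ misses $Y$. By compactness there are $r,K>0$ such that
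\begin{equation}\label{e.sphere}
\operatorname{diam}_F\sigma(x'+u+B_r)\leq K
\end{equation}
for all $u\in\partial B_s$ and all admissible $x'$ near $x$. We show that $\operatorname{diam}_F\sigma(x'+B_s)$ is bounded, which contradicts $\Delta(x)=\infty$.

Suppose that $\dim F\geq2$. The sphere is connected, so \eqref{e.sphere} bounds the diameter of $\sigma(x'+\partial B_s)$. A bounded power of $f^{-1}$ sends this set into a local graph. It is therefore contained in an embedded closed disc of bounded diameter in the leaf. The image of this disc under $h$ contains $x'+\partial B_s$ and has connected complement in $x'+F_0$. So it contains $x'+B_s$, as required.

Suppose that $\dim F=1$. Let $\omega$ be the norm of the derivative of $\sigma$ along $F_0$, and $J=\|Df|_F\|$. Equivariance and recurrence to a block give
$$\frac{\omega(y)}{\omega(y')}=\prod_{i\geq1}\frac{J(f^{-i}\sigma(y))}{J(f^{-i}\sigma(y'))}$$
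on a typical leaf. As $J$ is H\"older, $\omega$ has uniformly bounded distortion on arcs of length at most $1$. Let $n\geq 0$ be the first time at which $f^{-n}\sigma(x'+B_s)$ has length at most $1$. If $n>0$, this length is bounded below. By bounded distortion, so is the length of the part corresponding to an end interval of length $\min(r,s)$. By \eqref{e.sphere}, that part has length $O(e^{-cn})$. Hence $n$ is bounded, and so is the length of $\sigma(x'+B_s)$.
\end{proof}

By compactness there is $r>0$ with $\operatorname{diam}_F\sigma(x+B_r)\leq1$ for all typical $x$. Applying $f^{-n}$, which contracts the leaves uniformly, shows that every Lyapunov space in $F_0$ is uniform. Proposition~\ref{p.spread} concludes.
\end{proof}

\subsection{The index equals that of $L$: topological conjugacy}

\begin{Proposition}\label{p.same}
If $\dim F=\dim V^u$, then $h$ is a homeomorphism.
\end{Proposition}
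\begin{proof}
Now the typical stable and unstable leaves are tangent to $E$ and $F$ respectively. Work in $\RR^d$ and write $h=(h_E,h_F)\in V^s\oplus V^u$. Fix $z\in\Lambda$ and a small box around it in which $E$ and $F$ are almost constant. The typical leaves passing near $z$ cross the box as Lipschitz graphs. An \emph{$E$-plaque} or \emph{$F$-plaque} is a uniform limit of such graphs.

Plaques lie in $\Lambda$, and plaques of both types pass through every point of $\Lambda$ near $z$. An $E$-plaque $Q$ meets an $F$-plaque $P$ in exactly one point, which depends continuously on the pair. The function $h_F$ is constant on $Q$, and $h_E$ is constant on $P$.

Let $P,P'$ be $F$-plaques with the same value of $h_E$. If $Q$ is part of a typical leaf, then $h_E$ is injective on $Q$, so $Q\cap P=Q\cap P'$. By continuity this holds for every $E$-plaque $Q$. The symmetric statement holds too. Thus $Q\cap P$ is determined by its image under $h$, and $h$ is injective on $\Lambda$ near $z$.

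Fix plaques $P_0,Q_0$ through $z$. For $p\in P_0$ and $q\in Q_0$ near $z$, let $[p,q]$ be the intersection of an $E$-plaque through $p$ with an $F$-plaque through $q$. By the above, it is well defined, and $(p,q)\mapsto[p,q]$ is continuous and injective. By invariance of domain, $\Lambda$ contains a neighborhood of $z$. Hence $\Lambda=M$ and $h$ is a local homeomorphism. Being homotopic to the identity, it is a homeomorphism.
\end{proof}

\subsection{From a conjugacy to an Anosov element}

From now on $h$ is a homeomorphism, with inverse $\sigma$. Let $\nu$ be any ergodic $\alpha$-invariant measure. By \eqref{e.coarse}, the total multiplicity of each non-zero class $[\beta]$ for $\nu$ is at most $\dim V_{[\beta]}$. We call a class of $\rho$ \emph{full} if equality holds. In that case $\sigma(h(z)+V_{[\chi]})=W^{[\chi]}(z)$ for almost every $z$, by invariance of domain and globalization. So a full class satisfies:
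\begin{itemize}
\item[$(*)_\chi$] for $\nu$-almost every $z$, all $t\in V_\chi$ and all $q$ with $\chi(q)<0$, the point $\sigma(h(z)+t)$ lies in the stable manifold of $z$ for $\alpha(q)$.
\end{itemize}
This property is automatic if $\sigma$ is H\"older.

\begin{Lemma}\label{l.walls}
If $(*)_\chi$ holds for one $\chi$, then all classes are full. Moreover, at every wall vector the exponents of $\nu$ and of $\rho$ coincide, with multiplicity.
\end{Lemma}
\begin{proof}
Let $b_0$ be a wall vector of $\chi$, and take $a$ far along $b_0$ and $q=a+c$ as in Proposition~\ref{p.spread}. Let $z$ be $\nu$-generic. Apply Lemma~\ref{l.orbit} to $x=h(z)$ with $\e=1$, and put $z'=\sigma(x+t)$.

The growth rate of $\|\wedge^jD\alpha(na)(z')\|$ is within $1$ of $e_j(a)$. By $(*)_\chi$, the growth rate of $\|\wedge^jD\alpha(nq)(z')\|$ is the sum of the $j$ largest exponents of $\nu$ at $q$. The two rates differ by $O(|c|)$. Dividing by $|a|$ and letting $a\to\infty$, we see that the exponents of $\nu$ and $\rho$ coincide at $b_0$.

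In particular they have the same number of non-zero exponents at $b_0$. By the upper bound on multiplicities, all classes not proportional to $\chi$ are full. Apply the same argument to one of these classes, and then to all of them.
\end{proof}

\begin{Proposition}\label{p.anosov}
If $\dim F=\dim V^u$, then $f$ is Anosov.
\end{Proposition}
\begin{proof}
Let $\nu$ be ergodic for $\alpha$. By domination, the exponents of $f$ are all negative on $E$ or all positive on $F$. Accordingly, all classes in $V^s$ or all classes in $V^u$ are full. By Lemma~\ref{l.walls} every class is full. So $f$ has $\dim E$ negative and $\dim F$ positive exponents, and by domination they lie in $E$ and $F$ respectively. Apply Lemma~\ref{l.uniform} to $f$ and $f^{-1}$.
\end{proof}

\begin{Proposition}\label{p.periodic}
If $\sigma$ is H\"older, then $f$ has a dominated splitting whose dominating bundle has dimension $\dim V^u$.
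\end{Proposition}
\begin{proof}
The cocycle $Df\circ\sigma$ over $L$ is H\"older. By Theorem~\ref{thm.DG}, it suffices to show that every periodic point $p=\sigma(x)$ has the exponents of $L$. The $\alpha$-orbit of $p$ is finite, and Lemma~\ref{l.walls} applies to its invariant measure.

Fix a functional $\chi'$ of $\rho$, and let $V'$ be the sum of the spaces $V_{s\chi'}$ with $s\geq1$. Choose $\chi$ non-proportional to $\chi'$, and $b_0,a,q$ as in Proposition~\ref{p.spread}. Let $t$ be given by Lemma~\ref{l.orbit} for $x$, with $\e=1$. For $v\in V'$ with $|v|\leq r_0$, the points $\sigma(x+t)$ and $\sigma(x+t+v)$ lie in the stable manifold of $p$ for $\alpha(q)$. They approach each other at rate at least $e^{\lambda}$, where $\lambda=\chi'(q)+C_1$ and $C_1$ is independent of $a$. So they lie in one leaf of the strong stable foliation of that manifold defined by $\lambda$.

This foliation is invariant under the stabilizer of $p$. Its leaves are parallel affine subspaces in the normal form chart, so lying in the same leaf is a closed relation. Choose $b_n$ in the stabilizer with $\chi'(b_n)$ bounded and $\chi(b_n)\to-\infty$. Apply $\alpha(b_n)$ and pass to the limit. We find that $\sigma(x+v)$ lies in the leaf of $p$, for all small $v\in V'$.

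This point also lies in $W^{[\chi']}(p)$. Hence at least $\dim V'$ functionals $\beta\in[\chi']$ of $p$ satisfy $\beta(q)\leq\chi'(q)+C_1$. Letting $a\to\infty$, at least $\dim V'$ of them have the form $s\chi'$ with $s\geq1$.

Thus, in each class, the $i$-th largest functional of $p$ is at least the $i$-th largest functional of $\rho$. At each wall vector the sums of the positive exponents agree, by Lemma~\ref{l.walls}. Every class is positive on some wall vector. So all these inequalities are equalities.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.B}]
Make the reductions of Section~\ref{s.standing}. If $\dim F\neq\dim V^u$, Propositions~\ref{p.other} and \ref{p.periodic} provide another dominated splitting for which equality holds. In the case of equality, Propositions~\ref{p.same} and \ref{p.anosov} show that $f$ is Anosov. Theorem~\ref{thm.RW} concludes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.A}]
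The matrices $L_g$, for $g\in\cZ(f)$, form a group of units of the field $\QQ[L_f]$. If this group is not virtually cyclic, some $L_g$ is multiplicatively independent of $L_f$. Theorem~\ref{thm.B} applies to the action generated by $f$ and $g$. So $f$ is smoothly conjugate to an affine map with linear part $L_f$, hence to $L_f$.

For the last assertion, consider the elements of $\cZ(f)$ homotopic to the identity. On this subgroup, \eqref{e.cg} defines a homomorphism $g\mapsto c_g$ to the fixed point group of $L_f$, which has order $|\det(L_f-\Id)|$. An element of the kernel fixes every $z$ with $h^{-1}(h(z))=\{z\}$. If these points are dense, the kernel is trivial, and both conclusions follow.
\end{proof}

\appendix
\section{Proof of Theorem~\ref{thm.typical}}\label{s.appendix}

Let $\mu$ be any ergodic $\alpha$-invariant measure with $h_*\mu=\Leb$. Following an idea of Katok and Spatzier \cite{KSp}, used in the non-uniform setting in \cite{KK,KKR}, we produce symmetries of $h$ from the dynamics along a wall. Here that dynamics is only subexponential on the leaves, and the wall need not act ergodically. We replace recurrence by a counting argument.

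\subsection{Symmetries of the semi-conjugacy}

Fix a class $[\chi]$ of $\rho$, a wall vector $b_0$, and $a$ far along $b_0$. In this subsection $f=\alpha(a)$, $L=\rho(a)$, $V=V_{[\chi]}$, and $h_\chi$ is the $V$-component of the lift of $h$.

Consider the normal forms of Theorem~\ref{thm.normal}; Ruelle's inequality gives $N\geq1$. Call a coordinate \emph{slow} if its weight comes from a functional of $\mu$ in $[\chi]$, and \emph{fast} otherwise. A priori there may be no slow coordinate. We take $a$ so far that $\theta$ times any fast weight exceeds all slow weights and all exponents of $L$ on $V$. The group $G$ acts on the slow coordinates. A bar denotes this action, or the projection to these coordinates.

Let $D^s={\rm diag}(e^{sw_i})$. We may assume that all $P_{b,z}$ commute with $D^s$, and that, in measure,
\begin{equation}\label{e.subexp}
\big\|(D^{-j}P_{ja,z})^{\pm1}\big\|\leq e^{o(j)},\qquad
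\big\|\bar P_{b,z}^{\pm1}\big\|\leq e^{o(|b|)}\quad\text{for }\chi(b)\text{ bounded}.
\end{equation}
To see this, consider the polynomial functions on $U_a(z)$ which vanish at $z$ and have weight at most $\max w_i$. They form an invariant subquotient of a jet bundle of $M$, on which the cocycle is continuous. So the Oseledets theorem applies to them. Filtering by degree shows that their Lyapunov functionals are the sums associated with the monomials.

Replace each coordinate by its Oseledets component of the same weight. This changes the chart by an element of $G$. Each Oseledets space of $f$ is then spanned by the monomials of one weight, which gives the commutation and the first estimate. The second holds because the functionals of monomials in the slow coordinates vanish on $b_0$.

Define $H_z:\RR^N\to V$ by $H_z(v)=h_\chi(\Phi_zv)-h_\chi(z)$. Then
\begin{equation}\label{e.H}
H_{\alpha(b)z}\circ P_{b,z}=\rho(b)\circ H_z .
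\end{equation}
If $\bar v=\bar v'$, iterate backwards by $f$ and use the H\"older continuity of $h$. Our choice of $a$ gives $H_z(v)=H_z(v')$. We write $H_z(v)=\bar H_z(\bar v)$.

Let $\mathfrak g_z$ be the Lie algebra of the vector fields $X\in{\rm Lie}(G)$ for which the distributional derivative $XH_z$ is constant. Let $G_z$ be the corresponding connected subgroup, and put
$$T_z=\{XH_z:X\in\mathfrak g_z\}\subset V.$$
For $\gamma\in G_z$, the function $H_z\circ\gamma-H_z$ is a constant belonging to $T_z$. These objects are equivariant, so $\dim T_z$ is almost everywhere constant.

If $XH_z$ is constant near $0$, then $X\in\mathfrak g_z$. Indeed, the space of fields with $XH_z$ constant on a ball stabilizes as the radius tends to $0$, and globalization applies. Our goal is to show that $T_z=V$. Let $B$ be the unit ball of $\RR^N$.

\begin{Lemma}\label{l.stable}
For almost every $z$ there are $\e_z,C_z>0$ with the following property. Suppose that $\Theta\in G$, $\|\Theta-\Id\|\leq\e_z$, and $H_z\circ\Theta-H_z$ has oscillation at most $\eta$ on $B$. Then $\Theta=\gamma\Theta'$ with $\gamma\in G_z$ and $\|\Theta'-\Id\|\leq C_z\eta$.
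\end{Lemma}
\begin{proof}
Write $\Theta=\gamma\exp Y$, with $Y$ in a fixed complement of $\mathfrak g_z$. The factor $\gamma$ does not change the oscillation. If the lemma fails, there are non-zero $Y_n\to0$ in the complement with oscillations $\eta_n=o(|Y_n|)$. We may assume that $Y_n/|Y_n|\to Y$. Iterate $\exp Y_n$ about $s/|Y_n|$ times. In the limit, $H_z\circ\exp(sY)-H_z$ is constant on $\frac12B$ for small $s>0$. The constant is additive and continuous in $s$, so $Y\in\mathfrak g_z$. This is a contradiction.
\end{proof}

Choose $c>0$ such that $3c$ is less than every $w_i$, and less than every positive difference between the weight of a monomial and some $w_i$. Choose an integer $r$ with $r\min w_i>\max w_i+3c$.

Below, $\ell$ tends to infinity, and we write $z_i=f^{i\ell}z$ and $P_i=P_{\ell a,z_i}$. The constant $C_0$ depends only on $\alpha,a,r$ and the exponents. It is taken large enough that $e^{C_0\ell}$ bounds the losses from composing or conjugating with $f^{\pm\ell}$, $L^{\pm\ell}$ and $P_i^{\pm1}$.

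We call a point \emph{good} if the iterates named in the proofs lie in a block and satisfy the relevant instances of \eqref{e.subexp}. The number of these conditions is independent of $\ell$. We first choose all exponential rates, then the parameter $\e$ of the Lyapunov charts, then the block, and finally $\ell$. So good points have measure as close to $1$ as we wish.

\begin{Lemma}\label{l.charts}
For every $C$ there is $A\geq C$ such that, for every $K\geq0$ and large $\ell$, the following holds. If $z,z'$ are good and $d(z,z')\leq e^{-A\ell}$, there are $Q_0,\dots,Q_K\in G$ with
\begin{enumerate}
\item $d\big(f^{i\ell}\Phi_{z'}Q_i(v),\Phi_{z_i}(v)\big)\leq e^{-C\ell}$ for $|v|\leq e^{c\ell}$;
\item $Q_0=\Id+o(1)$, and $Q_{i+1}=Q_iP_i^{-1}q_i$ with $\|q_i-\Id\|\leq e^{-C\ell}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $m$ be a large integer, and take $A$ large in terms of $m$. In the Lyapunov chart of $z_{-2m}$, the local unstable manifolds of $z_{-2m}$ and $z'_{-2m}$ are graphs with small slope. Their values at the origin differ by $O(e^{(2mC_0-A)\ell})$. Apply the graph transform along the orbit of $z$.

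After $n$ steps, the new graphs come from a ball of radius $O(e^{-2cn})$ in the initial chart. The vertical distance grows at most by a factor $e^{O(\e n)}$, and so do the $C^{2r}$ norms. Interpolating, we obtain a small fixed ball $B'$ and, for $-m\leq i\leq K$, parametrizations $\iota_i:B'\to f^{i\ell}U_a(z')$ of these graphs with
$$\|\iota_i-\Phi_{z_i}\|_{C^r}\leq\delta:=e^{-(C+3C_0)\ell}.$$
This uses only that $m$ and $A$ are large in terms of $C$, and that $\e$ is small in terms of $m$ and $K$.

Put $\Xi_i=(f^{i\ell}\Phi_{z'})^{-1}\circ\iota_i$. The maps $\iota_{i+1}$ and $f^\ell\iota_iP_i^{-1}$ parametrize the same sheet, and both are close to $\Phi_{z_{i+1}}$. Hence, in the $C^r$ norm on $B'$,
\begin{equation}\label{e.Xi}
\Xi_{i+1}=\Xi_i\circ P_i^{-1}\circ\big(\Id+O(e^{C_0\ell}\delta)\big).
\end{equation}

By the inverse function theorem on jets, a map that is $C^r$-close to the identity factors as $q\circ(\Id+R)$. Here $q\in G$, the map $R$ has no sub-resonant Taylor term at $0$, and both $q-\Id$ and $R$ are bounded by a multiple of the distance of the map to the identity. By continuity of $\Phi$ on the block, we can write $\Xi_{-m}=Q_{-m}(\Id+R_{-m})$ with $Q_{-m}\in G$ and $\|R_{-m}\|_{C^r}=o(1)$.

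Conjugation by $D^\ell$ multiplies each Taylor term of such an $R$, and its remainder of order $r$, by at most $e^{-3c\ell}$. By \eqref{e.subexp},
$$\|P_i(\Id+R_i)P_i^{-1}-\Id\|_{C^r}\leq e^{-2c\ell}\|R_i\|_{C^r}.$$
Using \eqref{e.Xi} inductively, we get $\Xi_i=Q_i(\Id+R_i)$ and $Q_{i+1}=Q_iP_i^{-1}q_i$, with
$$\|q_i-\Id\|+\|R_{i+1}\|_{C^r}\leq e^{-c\ell}\|R_i\|_{C^r}+O(e^{C_0\ell}\delta).$$
For $m$ large, $\|R_i\|_{C^r}$ and $\|q_i-\Id\|$ are at most $e^{-(C+3C_0/2)\ell}$ when $i\geq-1$. So for these $i$, the map $f^{i\ell}\Phi_{z'}Q_i$ is within $O(e^{-(C+3C_0/2)\ell})$ of $\Phi_{z_i}$ on $\frac12B'$.

The map $P_{i-1}^{-1}q_{i-1}$ sends the ball of radius $e^{c\ell}$ into $\frac12B'$. One more application of $f^\ell$ therefore gives item (1). Finally, $Q_0\to\Id$ because $\Phi_{z'}Q_0$ and $\Phi_{z'}$ are both close to $\Phi_z$.
\end{proof}

Let $\chi_0>0$ be the smallest exponent of $L$ on $V$.

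\begin{Lemma}\label{l.pair}
There is $A$ such that, for every $K$, there is $C_1$ with the following property for large $\ell$. Let $z,z'$ be good with $d(z,z')\leq e^{-A\ell}$. Suppose that
$$|H_{z'}-H_z\circ P|\leq e^{-C_1\ell}\quad\text{on }2B,$$
for some $P\in G$ in a small neighborhood of the identity, depending only on the block. Then $h_\chi(z')-h_\chi(z)$ is within $e^{-\chi_0K\ell}$ of $T_z$.
\end{Lemma}
\begin{proof}
Apply Lemma~\ref{l.charts} with $\theta C=3C_0$, and take $C_1=(K+3)C_0$. Put
$$\Psi_i=P_{i\ell a,z}\circ P\circ Q_i,\qquad u=h_\chi(z)-h_\chi(z').$$
Lemma~\ref{l.charts}(2) gives $Q_i(B)\subset2B$. By \eqref{e.H}, the hypothesis and Lemma~\ref{l.charts}(1), we have on $B$
\begin{equation}\label{e.approx}
H_{z_i}\circ\Psi_i=L^{i\ell}H_{z'}\circ Q_i+O(e^{-3C_0\ell})=H_{z_i}+L^{i\ell}u+O(e^{-3C_0\ell}).
\end{equation}
Moreover, $\Psi_0$ is close to the identity and $\Psi_{i+1}=P_i\Psi_iP_i^{-1}q_i$.

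We claim that $\Psi_i=\gamma_i\Theta_i$, with $\gamma_i\in G_{z_i}$ and $\|\Theta_i-\Id\|=O(e^{-3C_0\ell})$. For $i=0$ this follows from Lemma~\ref{l.stable} and \eqref{e.approx}. If it holds for $i$, then $\Psi_{i+1}$ is an element of $G_{z_{i+1}}=P_iG_{z_i}P_i^{-1}$ composed with a map $o(1)$-close to the identity. Lemma~\ref{l.stable} and \eqref{e.approx} then give the claim for $i+1$.

Evaluate \eqref{e.approx} at $0$ for $i=K$. This shows that $L^{K\ell}u$ is within $o(1)$ of $T_{z_K}=L^{K\ell}T_z$, which proves the lemma.
\end{proof}

\begin{Proposition}\label{p.full}
$T_z=V$ for almost every $z$.
\end{Proposition}
\begin{proof}
Suppose not. Take $A$ from Lemma~\ref{l.pair}, then $K$ with $\chi_0K>2dA$, and then $C_1$. Let $A_2$ be given by Lemma~\ref{l.charts} for $C=(C_1+1)/\theta$. Put $\varrho=e^{-\chi_0K\ell}$, and choose $J$ with $J\chi_0K>2dA_2$.

Some functional of $\rho$ is positive on $b_0$. So we can choose $b_1,\dots,b_J\in\ZZ^2$ with $|b_j|=O(\ell)$ and $\chi(b_j)$ bounded, separated as in Lemma~\ref{l.fourier}(2). Consider the points $y$ such that $y$ and all $\alpha(b_j)y$ are good, and \eqref{e.subexp} holds for all $\bar P_{b_j,y}$. They have measure at least $1/2$. Divide them into $O(e^{dA_2\ell})$ sets $Y$ of diameter at most $e^{-A_2\ell}$.

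Fix such a set $Y$, a point $y_*\in Y$, and $b=b_j$. For $y\in Y$, Lemma~\ref{l.charts} with $K=0$ gives $Q_y\in G$, close to the identity, such that
$$|\bar H_y\circ\bar Q_y-\bar H_{y_*}|=O(e^{-(C_1+1)\ell})$$
on the ball of radius $e^{c\ell}$. Put $S_y=\bar P_{b,y}\bar Q_y\bar P_{b,y_*}^{-1}$. By \eqref{e.subexp}, $\|S_y^{\pm1}\|\leq e^{o(\ell)}$. Since $\rho(b)|_V$ is bounded, \eqref{e.H} gives
$$|\bar H_{\alpha(b)y}\circ S_y-\bar H_{\alpha(b)y_*}|=O(e^{-(C_1+1)\ell})$$
on the ball of radius $e^{c\ell/2r}$.

The $S_y$ lie in a finite-dimensional group and have subexponential size. So we can divide $Y$ into $e^{o(\ell)}$ parts, in each of which all $S_yS_{y'}^{-1}$ are as close to the identity as Lemma~\ref{l.pair} requires. Divide each part further into $O(e^{dA\ell})$ parts whose images under $\alpha(b)$ have diameter at most $e^{-A\ell}$.

For $y,y'$ in one part, Lemma~\ref{l.pair} applies to $z=\alpha(b)y$ and $z'=\alpha(b)y'$. Here $P$ is $S_yS_{y'}^{-1}$, extended by the identity on the fast coordinates. As $T_z\neq V$, the image of the part under $h\circ\alpha(b)$ lies within $\varrho$ of a bounded piece of a hyperplane. It is covered by $O(\varrho^{1-d})$ balls of radius $\varrho$.

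By the choice of $K$, the set $\rho(b_j)h(Y)$ is thus covered by $\varrho^{1/2-d}$ such balls, for every $j$. Lemma~\ref{l.fourier}(2) and $h_*\mu=\Leb$ give $\mu(Y)=O(\varrho^{J/2})$. Summing over $Y$, we get $1/2\leq O(e^{dA_2\ell}\varrho^{J/2})$. The right side tends to $0$, a contradiction.
\end{proof}

\subsection{The leaves}

Choose $X_1,\dots,X_n\in\mathfrak g_z$ such that the constants $X_iH_z$ form a basis of $V$. The projected fields $\bar X_i$ are linearly independent at every point, since the flow of a non-trivial combination changes $\bar H_z$. So there are at least $\dim V_{[\chi]}$ slow coordinates. This holds for every class, and $\dim M=d$. Hence equality holds for every class, and $\mu$ has no other functional.

For any $\bar v$, the map $s\mapsto\exp(s_1\bar X_1)\cdots\exp(s_n\bar X_n)\bar v$ is a local diffeomorphism at $0$, and its composition with $\bar H_z$ is an affine isomorphism. Thus $\bar H_z$ is a local diffeomorphism with a continuous global right inverse. The image of this inverse is open and closed, so $\bar H_z$ is a diffeomorphism. By \eqref{e.H}, its differential at $0$ conjugates the slow part of the derivative cocycle to $\rho|_V$. Therefore $\mu$ has the functionals of $\rho$.

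We have also shown that $h_\chi$ is a smooth submersion on $U_a(z)$ when $a$ is far along either wall vector of $\chi$. By \eqref{e.coarse} and globalization, $h$ maps $W^{[\chi]}(z)$ diffeomorphically onto $h(z)+V_{[\chi]}$.

Now let $a$ be any regular element, and use the normal forms of $U_a$. If $\chi(a)>0$, let $\psi_z:V_{[\chi]}\to\RR^N$ be the inverse of the last diffeomorphism, read in the chart $\Phi_z$. It is a polynomial of bounded degree. Indeed, with $y=\alpha(-ja)z$ we have
$$\psi_z=P_{ja,y}\circ\psi_y\circ\rho(-ja).$$
Replace $\psi_y$ by its Taylor polynomial of a large fixed order. The error tends to $0$ along the times at which $y$ lies in a block. So $\psi_z$ is a limit of polynomials of bounded degree.

The entropy of $\alpha(a)$ is at least that of $\rho(a)$, which is the sum of the positive exponents. By Ruelle's inequality and \cite{LY}, the conditional measures of $\mu$ on $U_a$ are equivalent to volume. In particular $U_a(z)\subset\Lambda$.

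Order the classes which are positive on $a$ by angle, as $[\chi_1],\dots,[\chi_p]$. Let $W_j(z)$ be the Pesin manifold of the classes $[\chi_j],\dots,[\chi_p]$, and let $V_j$ be the corresponding linear space. The manifold $W_j(z)$ lies in the unstable manifold of an element far along a wall vector of $\chi_j$. Hence $h_{\chi_j}$ is smooth on $W_j(z)$. By a dimension count at $z$ and globalization, it is a submersion onto, and its level set through $z$ is $W_{j+1}(z)$. By Fubini's theorem, the conditional measures on all $W_j$ are equivalent to volume.

\begin{Claim}
For almost every $z$, the map $h$ is a bijection from $W_j(z)$ onto $h(z)+V_j$. Its inverse is a polynomial of bounded degree in the chart $\Phi_z$.
\end{Claim}
\begin{proof}
This is known for $j=p$. Assume it for $j+1$, and write the points of $V_j$ as $(t,t')\in V_{[\chi_j]}\oplus V_{j+1}$. For almost every $t$, the level set of $h_{\chi_j}$ over $t$ is $W_{j+1}(w)$ for a generic $w$. So there is a unique point $\psi(t,t')$ of $W_j(z)$ over $h(z)+t+t'$, and it is polynomial in $t'$.

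For almost every $(t,t')$, the point $w=\psi(t,t')$ is generic. Then $W^{[\chi_j]}(w)$ gives a polynomial lift of $t'+V_{[\chi_j]}$. By uniqueness, this lift agrees with $\psi(\cdot,t')$ almost everywhere.

Thus $\psi$ is separately polynomial of bounded degree almost everywhere, and so it agrees almost everywhere with a polynomial. By continuity, this polynomial is a right inverse of $h$ with values in $W_j(z)$. Its image is closed and contains almost every point of $W_j(z)$. Hence it is onto.
\end{proof}

For $j=1$, the differential of the inverse at $h(z)$ maps each $V_{[\chi_i]}$ isomorphically onto the tangent space of $W^{[\chi_i]}(z)$. So it is invertible. By globalization the inverse is a diffeomorphism. This proves item (1) of Theorem~\ref{thm.typical}.

\subsection{The fibers}

We first prove item (3) for $w$ near $z$. Let $f=\alpha(a)$ with $a$ regular, and fix a block on which $h$ is uniformly bi-Lipschitz along local stable and unstable manifolds. We may assume that the orbit of $z$ visits the block with positive frequency in both time directions. Let $d(w,z)=\varrho$ be small. Replacing $f$ by $f^{-1}$ if necessary, suppose that the unstable component of $w$ dominates in the Lyapunov chart of $z$.

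As long as the orbit of $w$ stays in the charts, this component grows exponentially and the distance to the local unstable manifold decreases. The orbit leaves the charts at a time $n_0\leq C\log(1/\varrho)$. Let $n<n_0$ be the last visit of $z$ to the block, so that $n_0-n=o(n_0)$. The charts shrink at most like $e^{-\e n}$. Hence, at time $n$, the unstable component is at least $\varrho^{C\e}$, while the distance to the unstable manifold is $O(\varrho)$. For small $\e$,
$$d\big(h(f^nw),h(f^nz)\big)\geq c\varrho^{C\e}-O(\varrho^\theta)\geq\varrho^\theta .$$
Therefore $d(h(w),h(z))\geq\varrho^\theta\|\rho(a)\|^{-n}\geq\varrho^{1/\kappa}$, with $\kappa$ independent of $z$. In particular, $z$ is isolated in its fiber.

Next, let $z,z'$ be generic for two ergodic lifts of $\Leb$, possibly equal, and suppose that $h(z)=h(z')$. We show that $z=z'$ by an intersection argument, as in \cite{KR}. Lift both points over the same $x\in\RR^d$. By item (1), the unstable manifold of $z$ and the stable manifold of $z'$ have continuous parametrizations $\psi$ and $\psi'$ with
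$$h(\psi(t))=x+t\quad(t\in V^u_a),\qquad h(\psi'(t'))=x+t'\quad(t'\in V^s_a).$$
The map $(t,t')\mapsto\psi(t)-\psi'(t')$ is at bounded distance from a linear isomorphism, so it has a zero. Applying $h$ at this zero gives $t=t'=0$. Hence $z=z'$.

Suppose now that the fiber of $z$ is non-trivial on a set of positive measure. By ergodicity this holds almost everywhere. Choose measurably another point $z'$ in the fiber, and average the distribution of $(z,z')$ over $\ZZ^2$. A limit is an invariant measure on $\{h(z)=h(z')\}$ with first marginal $\mu$. It gives no mass to the diagonal, because on a block the distance from $z$ to the rest of its fiber is bounded below. Its second marginal is a lift of $\Leb$, and so are the ergodic components of that marginal. This contradicts the preceding paragraph.

So almost every fiber is a single point. By compactness, the local estimate then gives item (3) for all $w\in M$.

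Finally, let $z$ be typical and $h(w)\in h(z)+V^u_a$. By item (3), $d(f^{-n}w,f^{-n}z)$ decays exponentially along the visits of $f^{-n}z$ to a block. The gaps between these visits are $o(n)$, so it decays exponentially for all $n$. Hence $w\in U_a(z)$, where $h$ is injective. This proves item (2) and completes the proof of Theorem~\ref{thm.typical}. \qed

\begin{thebibliography}{GSXZ}\small
\bibitem[AP]{AP} R. Adler and R. Palais, Homeomorphic conjugacy of automorphisms on the torus. \emph{Proc. Amer. Math. Soc.} 16 (1965).
\bibitem[BP]{BP} L. Barreira and Y. Pesin, \emph{Nonuniform hyperbolicity}. Cambridge University Press, 2007.
\bibitem[Be]{Be} D. Berend, Multi-invariant sets on tori. \emph{Trans. Amer. Math. Soc.} 280 (1983).
\bibitem[BG]{BG} J. Bochi and N. Gourmelon, Some characterizations of domination. \emph{Math. Z.} 263 (2009).
\bibitem[BCW]{BCW} C. Bonatti, S. Crovisier and A. Wilkinson, The $C^1$ generic diffeomorphism has trivial centralizer. \emph{Publ. Math. IH\'ES} 109 (2009).
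\bibitem[BRW]{BRW} A. Brown, F. Rodriguez Hertz and Z. Wang, Smooth ergodic theory of $\ZZ^d$-actions. arXiv:1610.09997.
\bibitem[DWX]{DWX} D. Damjanovi\'c, A. Wilkinson and D. Xu, Pathology and asymmetry: centralizer rigidity for partially hyperbolic diffeomorphisms. \emph{Duke Math. J.} 170 (2021).
\bibitem[DG]{DG} J. DeWitt and A. Gogolev, Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms. \emph{Geom. Funct. Anal.} 34 (2024).
\bibitem[FKS]{FKS} D. Fisher, B. Kalinin and R. Spatzier, Global rigidity of higher rank Anosov actions on tori and nilmanifolds. \emph{J. Amer. Math. Soc.} 26 (2013).
\bibitem[FM]{FM} D. Fisher and K. Melnick, Smooth and analytic actions of ${\rm SL}(n,\RR)$ and ${\rm SL}(n,\ZZ)$ on closed $n$-dimensional manifolds. arXiv:2210.09516.
\bibitem[F]{F} J. Franks, Anosov diffeomorphisms. \emph{Proc. Sympos. Pure Math.} 14 (1970).
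\bibitem[GSXZ]{GSXZ} S. Gan, Y. Shi, D. Xu and J. Zhang, Centralizers of derived-from-Anosov systems on $\TT^3$: rigidity versus triviality. arXiv:2006.00450.
\bibitem[KK]{KK} B. Kalinin and A. Katok, Measure rigidity beyond uniform hyperbolicity: invariant measures for Cartan actions on tori. \emph{J. Mod. Dyn.} 1 (2007).
\bibitem[KKR]{KKR} B. Kalinin, A. Katok and F. Rodriguez Hertz, Nonuniform measure rigidity. \emph{Ann. of Math.} 174 (2011).
\bibitem[KSa]{KSa} B. Kalinin and V. Sadovskaya, Normal forms for non-uniform contractions. \emph{J. Mod. Dyn.} 11 (2017).
\bibitem[Ka]{Ka} A. Katok, Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES} 51 (1980).
\bibitem[KR]{KR} A. Katok and F. Rodriguez Hertz, Measure and cocycle rigidity for certain nonuniformly hyperbolic actions of higher-rank abelian groups. \emph{J. Mod. Dyn.} 4 (2010).
\bibitem[KSp]{KSp} A. Katok and R. Spatzier, Differential rigidity of Anosov actions of higher rank abelian groups and algebraic lattice actions. \emph{Proc. Steklov Inst. Math.} 216 (1997).
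\bibitem[LY]{LY} F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms, I. \emph{Ann. of Math.} 122 (1985).
\bibitem[PS]{PS} Y. Peres and W. Schlag, Two Erd\H{o}s problems on lacunary sequences: chromatic number and Diophantine approximation. \emph{Bull. Lond. Math. Soc.} 42 (2010).
\bibitem[RW]{RW} F. Rodriguez Hertz and Z. Wang, Global rigidity of higher rank abelian Anosov algebraic actions. \emph{Invent. Math.} 198 (2014).
\bibitem[Ru]{Ru} D. Ruelle, Ergodic theory of differentiable dynamical systems. \emph{Publ. Math. IH\'ES} 50 (1979).
\bibitem[Sa1]{Sa1} S. Sandfeldt, Centralizer classification and rigidity for some partially hyperbolic toral automorphisms. arXiv:2305.17494.
\bibitem[Sa2]{Sa2} S. Sandfeldt, Global rigidity for some partially hyperbolic abelian actions with 1-dimensional center. arXiv:2401.00654.
\bibitem[Sc]{Sc} S. Schreiber, On growth rates of subadditive functions for semiflows. \emph{J. Differential Equations} 148 (1998).
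\bibitem[Sm]{Sm} S. Smale, Mathematical problems for the next century. \emph{Math. Intelligencer} 20 (1998).
\end{thebibliography}

\end{document}
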